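\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Kap}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eop}{\hfill $\Box$}

\numberwithin{equation}{section}

\begin{document}

\vspace*{1.5cm}
\begin{center}
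{\Large \bf Time-independent bounds for the forced viscous Burgers equation.
The non-potential case on the two-dimensional torus}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{2mm}
\begin{quote}
\footnotesize
We prove that, for every viscosity $\nu>0$ and every bounded force $g$, the oscillation of a solution of
$(\partial_t-\nu\Delta)u+(u\cdot\nabla)u=g$ on the two-dimensional torus is bounded uniformly in time. For large times the bound is independent of the initial condition. Neither the force nor the velocity is assumed to be small or to be a gradient. In this generality the known bounds grow at least linearly in time. As a consequence, the equation driven by independent random kicks has a statistically stationary state, which is unique and exponentially mixing for non-degenerate Gaussian kicks. The proof follows the convex hull of the values of the velocity. Using the martingale property of the velocity along random characteristics, we show that the perimeter of this hull, once it is large enough, decreases by any prescribed amount in unit time.
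\end{quote}

\medskip
\noindent {\bf Keywords:} viscous Burgers equation, non-potential forcing, Burgers turbulence, maximum principle, random characteristics, stationary measure.

\smallskip
\noindent {\bf Mathematics Subject Classification (2020):} 35B40, 35B45, 35B50, 35Q35, 37L40, 60H30, 76F20.

\tableofcontents

\section{Introduction and scheme of proof}

\subsection{Introduction}

Removing the pressure and the incompressibility constraint from the Navier--Stokes equation leaves the viscous Burgers equation
\begin{equation}\label{eq:B}
(\partial_t-\nu\Delta+u\cdot\nabla)u=g,\qquad u\big|_{t=0}=u_0,
\end{equation}
for a velocity $u_t(x)=u(t,x)\in\R^d$, with viscosity $\nu>0$ and force $g$. It is a standard model for turbulence \cite{BK}. Its solutions are global, because the maximum principle gives
\begin{equation}\label{eq:mp}
\|u_t\|_\infty\le \|u_0\|_\infty+\int_0^t\|g_s\|_\infty\,ds .
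\end{equation}
Unterberger \cite{U1} deduced from (\ref{eq:mp}) bounds on the derivatives of $u$ which do not depend on time when $g=0$. In turbulence, however, the force acts forever, and the right-hand side of (\ref{eq:mp}) grows linearly. The first question about such a flow is whether dissipation balances the input, so that a steady regime exists. For periodic flows the answer is known to be positive when $u$ and $g$ are gradients, in which case (\ref{eq:B}) reduces to a scalar equation. We show that in dimension two it is positive with no such restriction.

\medskip

\noindent{\bf Assumptions.} {\em The dimension is $d=2$, and all data are defined on $\T^2=\R^2/\Z^2$.
\begin{itemize}
\item[(i)] (initial condition) $u_0$ is continuous.
\item[(ii)] (force) $g$ is locally H\"older continuous on $\R_+\times\T^2$.
\end{itemize}}

Under these assumptions (\ref{eq:B}) has a unique solution which is continuous on $\R_+\times\T^2$ and of class $C^{1,2}$ for $t>0$; see \cite{KL,LSU,U1}.

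\begin{Definition}
For a continuous field $f:\T^2\to\R^2$ and a unit vector $e\in S^1$, let
\begin{equation}
\osc f:=\max_{x,y}|f(x)-f(y)|,\qquad h_f(e):=\max_x\, e\cdot f(x),\qquad \Per(f):=\int_{S^1}h_f(e)\,de .
\end{equation}
\end{Definition}

By Cauchy's formula, $\Per(f)$ is the perimeter of the convex hull of $f(\T^2)$. It is subadditive, it does not change when a constant vector is added to $f$, and
\begin{equation}\label{eq:per}
2\osc f\le\Per(f)\le\pi\osc f,\qquad \Per(f)\le 2\pi\|f\|_\infty .
\end{equation}

\begin{Theorem}\label{th:main}
For every $\nu>0$ and $K\ge1$ there is a constant $R=R(\nu,K)$ such that every solution of (\ref{eq:B}) has the following properties.
\begin{itemize}
\item[(i)] (dissipation estimate) If $\int_t^{t+1}\|g_s\|_\infty\,ds\le K$ and $\Per(u_t)\ge R$, then
\begin{equation}\label{eq:diss}
\Per(u_{t+1})\le\Per(u_t)-K .
\end{equation}
\item[(ii)] (uniform estimate) If $\int_t^{t+1}\|g_s\|_\infty\,ds\le K$ for all $t\ge0$, then for all $t\ge 0$
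\begin{equation}\label{eq:unif}
\Per(u_t)\le\max\big(\Per(u_0)-K\lfloor t\rfloor,\ R+2\pi K\big)+2\pi K .
\end{equation}
In particular $\osc u_t$ is bounded, and $\limsup_{t\to\infty}\osc u_t\le R/2+2\pi K$ whatever the initial condition.
\end{itemize}
\end{Theorem}

We make some remarks on the statement.

\begin{enumerate}
\item (mean velocity) Only the oscillation can be bounded, since a constant force accelerates the whole fluid. By Galilean invariance the oscillation is also the quantity that controls the derivatives.

\item (initial condition) The shear flows $u=A\,e^{-4\pi^2\nu t}(\sin2\pi x_2,0)$ solve the unforced equation for every $A$. So, unlike in the potential case, there is no bound at a fixed time that is independent of $u_0$.

\item (viscosity) In the potential case the long-time bounds are uniform in $\nu$ \cite{Bor}. Here they cannot be. In section \ref{sec:ex} we give steady solutions with $\osc u\ge c\,e^{1/(9\nu)}$, driven by forces of mean zero whose derivatives are bounded uniformly in $\nu\le1$. Our proof is effective, but the value of $R$ that it gives is much larger, and we do not record it.

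\item (linear theory) One may regard (\ref{eq:B}) as a linear equation with a drift of size $A=\osc u$. The Harnack inequality then removes in unit time a fraction of the oscillation which is exponentially small in $A$. For general drifts this is all that is true, and it cannot balance an input of order one. The proof must use the fact that the drift is itself the transported quantity.

\item (periodicity) For a force localized in $\R^d$, a one-dimensional barrier gives a time-independent bound in every dimension (Proposition \ref{prop:loc}). The difficulty of the periodic case is that a fast stream passes through the force again and again.

\item (what is not proved) We do not know whether the theorem holds on $\T^d$ for $d\ge3$. We use that a closed geodesic of $\T^2$ cuts the plane into strips, whereas on $\T^3$ streams with different directions can avoid one another. Forces that are white in time are not covered either.
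\end{enumerate}

Parabolic regularity turns the theorem into the forced counterpart of the time-independent bounds of \cite{U1}.

\begin{Corollary}\label{cor:der}
Assume that $g$ and all its space derivatives are bounded on $\R_+\tim\T^2$. Then for every $j\ge1$ we have $\sup_{t\ge1}\|\nabla^ju_t\|_\infty<\infty$, and $\limsup_{t\to\infty}\|\nabla^ju_t\|_\infty\le C_j(\nu,g)$ with a constant independent of $u_0$.
\end{Corollary}

The second consequence concerns kicked Burgers turbulence \cite{BFK}. Let $\Phi$ be the time-one map of the unforced equation. Let $\xi_1,\xi_2,\ldots$ be independent, identically distributed continuous random fields on $\T^2$, whose law is invariant under translations. The kicked flow is $u_{n+1}=\Phi u_n+\xi_{n+1}$. Let $\Pi$ subtract from a field its spatial mean. In a frame moving with the mean velocity, the fluctuations of $u_n$ form the Markov chain
\begin{equation}\label{eq:chain}
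f_{n+1}=\Pi(\Phi f_n+\xi_{n+1})
\end{equation}
on the space of continuous fields of mean zero (see section \ref{sec:kicks}).

\begin{Theorem}\label{th:kicks}
Let $\nu>0$ be arbitrary.
\begin{itemize}
\item[(i)] (existence) If $\E\|\xi_1\|_\infty<\infty$, the chain (\ref{eq:chain}) has a stationary probability measure.
\item[(ii)] (uniqueness and mixing) Assume that $\Pi\xi_1$ is a centered Gaussian field whose Cameron--Martin space contains all fields of mean zero in some Sobolev space $H^r$. Then the stationary measure $\mu$ is unique, $\int e^{\lambda\|f\|_\infty}\mu(df)<\infty$ for every $\lambda$, and there are $C>0$ and $\rho<1$ such that for every deterministic $f_0$
\begin{equation}
\|{\rm Law}(f_n)-\mu\|_{TV}\le C\rho^n e^{\Per(f_0)} .
\end{equation}
\end{itemize}
\end{Theorem}

Part (ii) applies, for instance, to $\xi_1=\sum_{m\ne0}|m|^{-r}\zeta_m e^{2\pi{\rm i}m\cdot x}$ with $r>1$. Here the $\zeta_m$ are standard Gaussian vectors of ${\mathbb C}^2$, independent except that $\zeta_{-m}=\bar\zeta_m$.

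\bigskip

We now situate these results. Global existence for (\ref{eq:B}) goes back to Kiselev and Ladyzhenskaya \cite{KL}. It was extended to critical Sobolev data in \cite{PR}, and to data of infinite energy in \cite{U1,U2}. Random non-potential forces were treated by Brze\'zniak, Goldys and Neklyudov \cite{BGN}, and then in \cite{OS,DGWZ,BDZZ}. The article \cite{DGWZ} also studies large times, for a noise proportional to $u$. For an additive force, the a priori bounds in this literature rest on the maximum principle and grow with the time horizon.

Stationary states have been constructed in dimension one by Sinai \cite{Sin} and by E, Khanin, Mazel and Sinai \cite{EKMS}. They have been constructed for potential flows in higher dimension in \cite{IK,GIKP,Bor}. These works use the Cole--Hopf transformation, a variational formula, or a one-sided bound on $\nabla u$. None of these tools is available in the presence of vorticity. Nor is there an energy balance like the one behind the ergodic theory of the two-dimensional Navier--Stokes equation \cite{KS}. The non-potential case is singled out as open in the survey \cite{BK}; see also the introductions of \cite{BGN,OS}. To our knowledge, Theorems \ref{th:main} and \ref{th:kicks} give the first time-independent bound and the first stationary state for non-potential periodic flows under an additive force of arbitrary size.

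Several ingredients below are classical. The martingale property of the velocity along random characteristics is used in \cite{CI,U2}. The invariance of convex sets is Weinberger's form of the maximum principle \cite{Wei}. The counting of caps in section 2 is in the spirit of the cap coverings of B\'ar\'any and Larman \cite{BL}.

\subsection{Scheme of proof}

Everything follows from Theorem \ref{th:main} (i) with $t=0$. Let $\cC$ be the convex hull of $u_0(\T^2)$. We assume that the perimeter drops by less than $K$ during $[0,1]$, and we show that $\cC$ cannot be large. Along a backward random characteristic the velocity is, up to an error $K$, a martingale with values in $\cC$. There are three steps.

\medskip\noindent{\em Corners} (section 2). For most directions $e$, the characteristic issued from the maximum point of $e\cdot u_1$ keeps its velocity in a cap of $\cC$ of bounded depth. Disjoint caps correspond to disjoint regions of space-time, and diffusion forces each region to have a certain volume. Counting shows that most caps have bounded length. Thus $\cC$ has corners in almost all directions, and each corner carries a characteristic whose velocity is constant up to a bounded error.

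\medskip\noindent{\em Confinement} (section \ref{sec:conf}). Two distant corners represent two streams which pass each other at high speed without mixing. On $\T^2$ this is only possible if they run in parallel closed lanes. Hence, with probability close to one, the first characteristic stays in a strip parallel to the relative velocity.

\medskip\noindent{\em Escape} (section \ref{sec:esc}). A particle whose velocity is a martingale can be held in a strip only by rare excursions of its velocity to very large transverse values, of both signs. If $\cC$ lies essentially on one side of the strip's direction, one of the signs is not available and the particle escapes. When $\cC$ is large, one can choose the second corner so that this happens (section \ref{sec:end}).

\bigskip

{\em Notations.} Functions on $\T^2$ are identified with periodic functions on $\R^2$. We denote by $B$ a planar Brownian motion with covariance $2\nu s\,{\rm Id}$ at time $s$, and by $(\cF_s)$ its filtration. The total variation distance is $\sup_A|\PP(A)-\QQ(A)|$. The Lebesgue measure of a set $A$, on $S^1$ or on the torus, is $|A|$. The vector $e^\perp$ is $e$ rotated by $\pi/2$. In sections 2 and 3 all constants may depend on $\nu$ and $K$, and never on $u$ or $g$.

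\section{Initial estimates}

\subsection{Random characteristics}

Let $\cL:=\partial_t-\nu\Delta+u\cdot\nabla$. For $v\in\R^2$, let $\bar u$ and $\Psi_v$ be the continuous solutions of the linear equations
\begin{equation}
\cL\bar u=0,\quad \bar u\big|_{t=0}=u_0;\qquad\qquad \cL\Psi_v=0,\quad \Psi_v\big|_{t=0}=|u_0-v| .
\end{equation}
The {\em characteristic issued from} $(t,x)$ is the process in $\R^2$ defined for $0\le s\le t$ by
\begin{equation}\label{eq:X}
X_s=x-\int_0^sV_r\,dr+B_s,\qquad V_s:=u(t-s,X_s).
\end{equation}
We also set $M_s:=\bar u(t-s,X_s)$.

\begin{Lemma}\label{lem:char}
\begin{itemize}
\item[(i)] $M_s$ and $\Psi_v(t-s,X_s)$ are bounded continuous martingales.
\item[(ii)] At every point $(t,x)$ we have $\bar u\in\cC$, $\ |\bar u-v|\le\Psi_v$ and $|u-\bar u|\le\int_0^t\|g_s\|_\infty\,ds$.
\item[(iii)] $\Per(u_t)\le\Per(u_0)+2\pi\int_0^t\|g_s\|_\infty\,ds$.
\end{itemize}
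\end{Lemma}

{\bf Proof.} It\^o's formula gives (i). It also gives
\[
\bar u(t,x)=\E\,u_0(X_t),\qquad \Psi_v(t,x)=\E|u_0(X_t)-v|,\qquad (u-\bar u)(t,x)=\E\int_0^tg(t-s,X_s)\,ds .
\]
This implies (ii), and (iii) follows from (ii). \eop

\medskip

From now on, until the conclusion in section \ref{sec:end}, we assume that
\begin{equation}\label{eq:H}
\int_0^1\|g_s\|_\infty\,ds\le K\qquad\hbox{and}\qquad\Per(u_1)>\Per(u_0)-K .
\end{equation}
In particular $|V_s-M_s|\le K$ along every characteristic issued at a time $t\le1$. We write $h:=h_{u_0}$ for the support function of $\cC$.

\begin{Definition}
A pair $(x,v)\in\R^2\times\cC$ is a {\em $U$-corner} if $\Psi_v(1,x)\le U$. It is a $U$-corner {\em in the direction} $e\in S^1$ if moreover $e\cdot v\ge h(e)-U$. Its characteristic is the one issued from $(1,x)$.
\end{Definition}

\begin{Theorem}[corners are dense]\label{th:corners}
For every $\eps\in(0,1]$ there is $U(\eps)\ge K$ such that every arc of $S^1$ of length $\eps$ contains a direction in which there is a $U(\eps)$-corner.
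\end{Theorem}

\subsection{Existence of corners}

We prove Theorem \ref{th:corners}. Put $U:=320K/\eps$. For $e\in S^1$ define the depth of a point $z\in\cC$, the cap of depth $U$, and its length, by
\begin{equation}\label{eq:cap}
\phi_e(z):=h(e)-e\cdot z\ge0,\qquad \Kap(e):=\{z\in\cC:\phi_e(z)\le U\},\qquad \ell(e):=\max_{z,z'\in\Kap(e)}e^\perp\cdot(z-z').
\end{equation}
Let $x_e$ be a maximum point of $e\cdot u_1$, and let $v_e:=\bar u(1,x_e)\in\cC$. By Lemma \ref{lem:char} (ii),
\[
0\le\phi_e(v_e)\le D(e):=h(e)-h_{u_1}(e)+K .
\]
By (\ref{eq:H}) we have $\int_{S^1}D\le(1+2\pi)K\le8K$. Hence the set of good directions $\cG:=\{e:D(e)\le U/10\}$ satisfies
\begin{equation}\label{eq:good}
|S^1\setminus\cG|\le\eps/4 .
\end{equation}

The next lemma says that the values in a good cap occupy a volume much larger than $1/\ell(e)$.

\begin{Lemma}\label{lem:vol}
There are $c=c(\nu)>0$ and $\ell_0=\ell_0(U)$ such that, if $e\in\cG$ and $\ell(e)\ge\ell_0$, the set $S_e:=\{(t,x)\in[0,1]\times\T^2:\bar u(t,x)\in\Kap(e)\}$ has measure
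\begin{equation}
|S_e|\ge c\,\ell(e)^{-9/10}.
\end{equation}
\end{Lemma}

{\bf Proof.} Write $\ell=\ell(e)$, and use the superscripts $1,2$ for the coordinates along $e^\perp$ and $e$. Below, $o(1)$ denotes a quantity which tends to $0$ as $\ell\to\infty$, at a rate depending only on $\nu,K,U$.

\medskip\noindent{\em Stopping.} Consider the characteristic issued from $(1,x_e)$, and let $T$ be the first time at which $\phi_e(M_s)$ reaches $U$. The process $\phi_e(M_s)$ is a non-negative martingale starting below $U/10$, so $\PP(T\le1)\le1/10$. Let $\hat M_s:=M_{s\wedge T}\in\Kap(e)$. Let $\hat V_s:=V_s$ for $s<T$ and $\hat V_s:=\hat M_s$ for $s\ge T$, and put
\[
\hat X_s:=x_e-\int_0^s\hat V_r\,dr+B_s .
\]
Then $\hat X=X$ on $\{T>1\}$, and we always have
\begin{equation}\label{eq:hat}
|\hat V_s-\hat M_s|\le K,\qquad |\hat V^2_s-h(e)|\le U+K .
\end{equation}

\noindent{\em Choice of times.} Let
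\[
\tau_1:=\ell^{-7/10},\qquad \tau_2:=\ell^{-11/10},\qquad s_1:=s+\tau_1,\qquad s_2:=s_1+\tau_2 ,
\]
with $\ell$ so large that $\tau_1+\tau_2\le1/2$. The function $\sigma(s):=\E|\hat M^1_s-\hat M^1_0|^2$ is non-decreasing and at most $\ell^2$. The integrals of $\sigma(s_1)-\sigma(s)$ and of $\sigma(s_2)-\sigma(s_1)$ over $s\in[0,1/2]$ are therefore at most $\tau_1\ell^2$ and $\tau_2\ell^2$. So, for all $s$ in a subset of $[0,1/2]$ of measure at least $3/10$,
\begin{equation}\label{eq:times}
\sigma(s_1)-\sigma(s)\le10\,\tau_1\ell^2,\qquad \sigma(s_2)-\sigma(s_1)\le10\,\tau_2\ell^2 .
\end{equation}
Fix such an $s$. Recall that $\sigma(r')-\sigma(r)=\E|\hat M^1_{r'}-\hat M^1_r|^2$ for $r\le r'$.

\medskip\noindent{\em Localization.} The point $Z:=\hat X_s-(\tau_1+\tau_2)\hat M_s$ is $\cF_s$-measurable. By (\ref{eq:hat}) and (\ref{eq:times}),
\begin{equation}\label{eq:loc}
\E|\hat X_{s_2}-Z|\le\sqrt{8\nu\tau_1}+2\tau_1\big(K+U+\sqrt{20\tau_1}\,\ell\big)=o(1),
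\end{equation}
since $\tau_1^{3/2}\ell=\ell^{-1/20}$. This prevents the characteristic from winding around the torus between $s$ and $s_2$.

\medskip\noindent{\em Change of measure.} Define the process $b$ by
\[
b^1_r:=(\hat V^1_r-\hat M^1_{s_1})\,{\bf 1}_{[s_1,s_2]}(r),\qquad b^2_r:=(\hat V^2_r-h(e))\,{\bf 1}_{[s,s_2]}(r).
\]
Since $\tau_2^2\ell^2=\ell^{-1/5}$, we have
\[
\E\int_0^1|b_r|^2dr\le\tau_2(2K^2+20\tau_2\ell^2)+2\tau_1(U+K)^2=o(1).
\]
By Lemma \ref{lem:girsanov} there is a probability $\QQ$, at distance $o(1)$ from $\PP$, under which $\tilde B:=B-\int_0^\cdot b$ is a Brownian motion. Now
\[
\hat X_{s_2}=Y+\tilde B_{s_2}-\tilde B_{s_1},\qquad Y^1:=\hat X^1_{s_1}-\tau_2\hat M^1_{s_1},\qquad Y^2:=\hat X^2_s-(\tau_1+\tau_2)h(e)+\tilde B^2_{s_1}-\tilde B^2_s ,
\]
and $Y$ is $\cF_{s_1}$-measurable. Let $p_\tau$ be the centered Gaussian density on $\R$ with variance $2\nu\tau$. Under $\QQ$, the conditional density of $\hat X_{s_2}$ given $\cF_s$ is
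\[
\E_\QQ\big[p_{\tau_2}(y^1-Y^1)\,p_{\tau_2}(y^2-Y^2)\,\big|\,\cF_s\big]\le\|p_{\tau_2}\|_\infty\|p_{\tau_1+\tau_2}\|_\infty\le\frac{\ell^{9/10}}{4\pi\nu}.
\]

\noindent{\em Conclusion.} Let $S$ be the periodic set of those $y$ for which $\bar u(1-s_2,y)\in\Kap(e)$, and let $|S|$ be its area in $\T^2$. Its intersection with a unit disc has area at most $4|S|$. On $\{T>1\}$ we have $\hat X_{s_2}\in S$. Using (\ref{eq:loc}),
\[
\frac9{10}\le\PP(\hat X_{s_2}\in S)\le o(1)+\QQ\big(\hat X_{s_2}\in S,\ |\hat X_{s_2}-Z|\le1\big)\le o(1)+\frac{\ell^{9/10}}{\pi\nu}\,|S| .
\]
Thus $|S|\ge\nu\,\ell^{-9/10}$ for large $\ell$. Integrating over the admissible $s$ ends the proof. \eop

\bigskip

{\bf Proof of Theorem \ref{th:corners}.} For $\lambda\ge\ell_0$, let $\cG_\lambda:=\{e\in\cG:\lambda<\ell(e)\le2\lambda\}$. By Lemma \ref{lem:vol}, Fubini's theorem and the geometric Lemma \ref{lem:caps},
\[
c\,(2\lambda)^{-9/10}\,|\cG_\lambda|\le\int_{\cG_\lambda}|S_e|\,de=\int_0^1\!\!\int_{\T^2}\big|\{e\in\cG_\lambda:\bar u(t,x)\in\Kap(e)\}\big|\,dx\,dt\le\frac{16\pi U}{\lambda}.
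\]
Summing over $\lambda,2\lambda,4\lambda,\ldots$ gives $|\{e\in\cG:\ell(e)>\lambda\}|\le CU\lambda^{-1/10}$. Choose $\lambda=\lambda(\eps)$ so that this is at most $\eps/4$. By (\ref{eq:good}), every arc of length $\eps$ then contains a direction $e\in\cG$ with $\ell(e)\le\lambda$.

For such an $e$, the diameter of $\Kap(e)$ is at most $\lambda+U$. Let $z\in\cC$. If $\phi_e(z)>U$, the point $v_e+\frac{U}{2\phi_e(z)}(z-v_e)$ belongs to $\Kap(e)$. So in all cases
\[
|z-v_e|\le(\lambda+U)\big(1+2\phi_e(z)/U\big).
\]
Take $z=u_0(X_1)$, where $X$ is issued from $(1,x_e)$. Since $\E\,\phi_e(u_0(X_1))=\phi_e(v_e)\le U/10$, we get $\Psi_{v_e}(1,x_e)\le2(\lambda+U)$. Hence $(x_e,v_e)$ is a $U(\eps)$-corner in the direction $e$, with $U(\eps):=2(\lambda+U)$. \eop

\section{Proof of main theorem}

\begin{Definition}
Let $k\in S^1$ and $q>0$. A characteristic $X$ issued at time $1$ is {\em $q$-confined in the direction $k$} if there is a deterministic function $\gamma:[0,1/2]\to\R^2$ such that
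\begin{equation}
\PP\big(\,|k\cdot(X_s-\gamma_s)|\le1\ \hbox{ for all }s\le1/2\,\big)\ge1-q .
\end{equation}
\end{Definition}

The definition does not change when $k$ is replaced by $-k$.

\subsection{Distant corners are confined}\label{sec:conf}

We first show that two points carrying very different and nearly constant velocities cannot be on a collision course.

\begin{Lemma}\label{lem:align}
Let $U\ge K$, $\tau:=\min\big(1/4,\nu/(60U)^2\big)$ and $t\in[1/2,1]$. Assume that $\Psi_v(t,x)\le U$, $\Psi_{v'}(t,x')\le U$ and $|v'-v|>22U$. Then
\begin{equation}
\dist\big(x-x'+s(v'-v),\,\Z^2\big)\ge\sqrt{\nu s}\qquad\hbox{for all }0<s\le2\tau .
\end{equation}
\end{Lemma}

{\bf Proof.} Consider the characteristic issued from $(t,x)$, and let $T$ be the first time at which $\Psi_v(t-r,X_r)$ reaches $10U$. By Doob's inequality, $\PP(T\le t)\le1/10$. Before time $T$ we have $|V_r-v|\le11U$.

Let $A:=\{y:|u(t-s,y)-v|\le11U\}$ and $b_r:=(V_r-v){\bf 1}_{r<T}$. On $\{T>s\}$, the point $x-sv+B_s-\int_0^sb$ equals $X_s$ and lies in $A$. Lemma \ref{lem:girsanov} therefore gives
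\[
\PP(x-sv+B_s\in A)\ge\frac9{10}-11U\sqrt{\frac{s}{8\nu}}\ge\frac8{10}.
\]
The same holds for $x',v'$ and the corresponding set $A'$. The sets $A$ and $A'$ are periodic and disjoint. So for each $n\in\Z^2$, the laws of $x-sv+B_s$ and of $x'-sv'+n+B_s$ are at distance at least $6/10$. By Lemma \ref{lem:girsanov} with a constant drift, this distance is at most $|x-x'+s(v'-v)-n|/\sqrt{8\nu s}$. \eop

\begin{Theorem}[confinement]\label{th:conf}
For $U_1\ge K$ and $q\in(0,1/2]$ there is $L=L(U_1,q)$ with the following property. Let $(x,v)$ and $(x',v')$ be $U_1$-corners with $|v'-v|\ge L$. Then there is $k\in S^1$ with $|k\cdot(v'-v)|\le L$ such that the characteristic of $(x,v)$ is $q$-confined in the direction $k$.
\end{Theorem}

{\bf Proof.} Let $U:=U_1/q$ and $w:=v'-v$, and let $\tau$ be as in Lemma \ref{lem:align}. Let $H$ be the constant of Lemma \ref{lem:kron} for $\delta=\sqrt{\nu\tau}$. We choose $L$ so large that
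\begin{equation}\label{eq:L}
L>22U,\qquad L\ge 2H/\tau,\qquad 2H/L<\min\big(2\tau,\ \nu\tau^2/H^2\big).
\end{equation}

Let $X$ be the characteristic of $(x,v)$. By Doob's inequality, the event
\[
\cE:=\{\Psi_v(1-s,X_s)\le U\hbox{ for all }s\le1/2\}
\]
has probability at least $1-q$. The corresponding event for $(x',v')$ is not empty. We may thus fix one continuous path $\gamma$ with $\gamma_0=x'$ and $\Psi_{v'}(1-s,\gamma_s)\le U$ for $s\le1/2$. By Lemma \ref{lem:align}, on $\cE$,
\begin{equation}\label{eq:avoid}
\dist(X_s-\gamma_s+rw,\Z^2)\ge\sqrt{\nu r}\qquad\hbox{for all }s\le1/2,\ \ 0<r\le2\tau .
\end{equation}
Taking $s=0$, we see that the segment $x-x'+[1,2]\,\tau w$ stays at distance at least $\sqrt{\nu\tau}$ from $\Z^2$. Lemma \ref{lem:kron} provides a primitive vector $m\in\Z^2$ with $|m|\le H$ and $|m\cdot w|\le H/\tau$. Let $k:=m/|m|$, and write $w=w_0+(k\cdot w)k$. Then
\[
|k\cdot w|\le H/\tau\le L/2,\qquad |w_0|\ge L/2 .
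\]

We claim that, on $\cE$, the number $m\cdot(X_s-\gamma_s)$ is never an integer. Suppose that it is, and let $y:=X_s-\gamma_s$. Since $m$ is primitive, the line $y+\R w_0$ contains points of $\Z^2$, spaced at distance $|m|$. So $y+rw_0\in\Z^2$ for some $r\in(0,2H/L]$. By (\ref{eq:L}),
\[
\dist(y+rw,\Z^2)\le rH/\tau<\sqrt{\nu r},
\]
which contradicts (\ref{eq:avoid}).

By continuity, on $\cE$ the number $m\cdot(X_s-\gamma_s)$ stays within distance $1$ of its initial value $m\cdot(x-x')$. Since $|m|\ge1$, this is confinement along the path $\gamma+x-x'$. \eop

\subsection{Escape from a strip}\label{sec:esc}

In the next statement it is essential that $\eta$ does not depend on $r$.

\begin{Theorem}[escape]\label{th:escape}
For every $U_0\ge K$ there is $\eta=\eta(U_0)\in(0,1/2]$ with the following property. Let $(x,v)$ be a $U_0$-corner, $k\in S^1$ and $r\ge1$, and assume that
\begin{equation}\label{eq:side}
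k\cdot(z-v)\le\eta|z-v|+r\qquad\hbox{for all }z\in\cC .
\end{equation}
Then the characteristic of $(x,v)$ is not $(\eta/r)$-confined in the direction $k$.
\end{Theorem}

{\bf Proof.} Suppose that it is. Let $\cE$ be the confinement event, so that $\PP(\cE^c)\le\eta/r\le1/2$. Put
\[
Y_s:=k\cdot(X_s-x+sv),\qquad \beta_s:=k\cdot(M_s-v),\qquad W_s:=k\cdot B_s .
\]
By Lemma \ref{lem:char}, $\beta$ is a martingale and $\E|M_s-v|\le U_0$. By (\ref{eq:X}), for $0\le s\le s'\le1$,
\begin{equation}\label{eq:Y}
\Big|\,Y_{s'}-Y_s+\int_s^{s'}\beta-(W_{s'}-W_s)\Big|\le K .
\end{equation}
In particular $\E|Y_s|\le a:=U_0+K+\sqrt{2\nu}$. For fixed $s\le1/2$, the values taken by $Y_s$ on $\cE$ lie in an interval of length $2$. Since $\PP(\cE)\ge1/2$, it follows that
\begin{equation}\label{eq:A0}
|Y_s|\le A_0:=2a+2\qquad\hbox{on }\cE .
\end{equation}

\noindent{\em The drift is bounded on one side.} Let
\[
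J:=\int_{1/4}^{1/2}\beta_s\,ds-(W_{1/2}-W_{1/4}),\qquad\hbox{so that}\qquad\beta_{1/4}=4\,\E[J\,|\,\cF_{1/4}].
\]
On $\cE$ we have $J\le2A_0+K$, by (\ref{eq:Y}) and (\ref{eq:A0}). On $\cE^c$ we use (\ref{eq:side}) with $z=M_s$. This gives
\[
(J-2A_0-K)_+\le\eta\int_{1/4}^{1/2}|M_s-v|\,ds+{\bf 1}_{\cE^c}\big(r+|W_{1/2}-W_{1/4}|\big).
\]
Let $A_1:=4(2A_0+K)$. By the inequalities of Jensen and Cauchy--Schwarz,
\[
\E(\beta_{1/4}-A_1)_+\le\delta:=4\big(\eta U_0+\eta+\sqrt{\nu\eta}\,\big).
\]
Doob's inequality for the submartingale $(\beta_s-A_1)_+$ shows that $\sup_{s\le1/4}\beta_s\le A_1+1$, except on an event of probability at most $\delta$.

\medskip\noindent{\em The Brownian motion leaves on the other side.} Outside this event and $\cE^c$, the bounds (\ref{eq:Y}) and (\ref{eq:A0}) give
\[
W_{1/4}\le Y_{1/4}+\int_0^{1/4}\beta_s\,ds+K\le A_2:=A_0+A_1+1+K .
\]
Therefore $\PP(W_{1/4}>A_2)\le\delta+\eta$. The left-hand side is a positive number which depends only on $\nu$, $K$ and $U_0$. This is a contradiction if $\eta$ is small enough. \eop

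\subsection{Conclusion}\label{sec:end}

{\bf Proof of Theorem \ref{th:main} (i).} By translation in time we may take $t=0$. It suffices to show that (\ref{eq:H}) implies $\Per(u_0)<R$ for some $R=R(\nu,K)$.

\medskip\noindent{\em Constants.} With the functions of Theorems \ref{th:corners}, \ref{th:conf} and \ref{th:escape}, define successively
\[
U_0:=U(1),\qquad \eta:=\eta(U_0),\qquad\eps:=\eta/5,\qquad U_1:=\max(U_0,U(\eps)),\qquad N:=\lceil4/\eps\rceil .
\]
Let $r_0:=U_0/\sin(\eps/2)\ge1$. For $0\le j<N$, let
\begin{equation}\label{eq:rj}
L_j:=L(U_1,\eta/r_j),\qquad r_{j+1}:=\frac{1}{\sin\eps}\Big(U_1+r_j+\frac{L_j}{\sin\eps}\Big),
\end{equation}
and let $R:=2\pi r_N$. Assume (\ref{eq:H}) and $\Per(u_0)\ge R$. We derive a contradiction.

\medskip\noindent{\em A side of $\cC$.} By Theorem \ref{th:corners} there is a $U_0$-corner $(x,v)$ in some direction $e_0$. Let $\cC':=\cC-v$. Then $e_0\cdot z\le U_0$ on $\cC'$. By (\ref{eq:per}), $\cC'$ contains a point of norm at least $r_N$.

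Let $\theta(z)\in(-\pi,\pi]$ be the polar angle of $z$ measured from $-e_0$, and let $n(\theta)$ be the unit vector with angle $\theta$. If $z\in\cC'$ and $|z|\ge r_0$, then $|\theta(z)|\le(\pi+\eps)/2$. The numbers
\[
\alpha_j:=\max\{\theta(z):z\in\cC',\ |z|\ge r_j\},\qquad0\le j\le N,
\]
are non-increasing and lie in an interval of length $\pi+\eps<4$. So there is $j<N$ with $\alpha_j-\alpha_{j+1}\le\eps$. Write $\alpha:=\alpha_j$. Then
\begin{equation}\label{eq:angle}
\theta(z)-\alpha\in[-\pi-\eps,0]\qquad\hbox{for all }z\in\cC'\hbox{ with }|z|\ge r_j .
\end{equation}
The vector $k_0:=n(\alpha+\pi/2)$ satisfies $k_0\cdot z=|z|\sin(\theta(z)-\alpha)$. Hence
\begin{equation}\label{eq:k0}
k_0\cdot z\le\eps|z|+r_j\qquad\hbox{for all }z\in\cC' .
\end{equation}

\noindent{\em A distant corner on this side.} By Theorem \ref{th:corners} there is a $U_1$-corner $(x',v')$ in a direction $e=n(\alpha+\pi/2-\delta)$, for some $\delta\in[2\eps,3\eps]$. Note that
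\[
e\cdot z=|z|\sin(\theta(z)-\alpha+\delta).
\]
At a point $z$ realizing $\alpha_{j+1}$, the argument of the sine lies in $[\eps,3\eps]$. Thus $\max_{\cC'}e\cdot z\ge r_{j+1}\sin\eps$. By (\ref{eq:rj}), the vector $w:=v'-v\in\cC'$ satisfies
\[
|w|\ge e\cdot w\ge r_{j+1}\sin\eps-U_1=r_j+L_j/\sin\eps .
\]
By (\ref{eq:angle}), the number $\theta(w)-\alpha+\delta$ lies in $(-\pi,\delta]$. Its sine is positive, so $\theta(w)\in[\alpha-3\eps,\alpha]$.

\medskip\noindent{\em Contradiction.} Since $|w|\ge L_j$, Theorem \ref{th:conf} shows that the characteristic of $(x,v)$ is $(\eta/r_j)$-confined in a direction $k$ with $|k\cdot w|\le L_j\le|w|\sin\eps$. After changing the sign of $k$ if necessary, $k$ makes an angle at most $\eps$ with $w^\perp$, and hence at most $4\eps$ with $k_0$. By (\ref{eq:k0}),
\[
k\cdot z\le5\eps|z|+r_j=\eta|z|+r_j\qquad\hbox{for all }z\in\cC' .
\]
This contradicts Theorem \ref{th:escape} with $r=r_j$. \eop

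\bigskip

{\bf Proof of Theorem \ref{th:main} (ii).} By (i) and Lemma \ref{lem:char} (iii), for every integer $n\ge0$,
\[
\Per(u_{n+1})\le\max\big(\Per(u_n)-K,\ R+2\pi K\big).
\]
By induction, $\Per(u_n)\le\max(\Per(u_0)-nK,\,R+2\pi K)$. Applying Lemma \ref{lem:char} (iii) on $[\lfloor t\rfloor,t]$ gives (\ref{eq:unif}). The bounds on the oscillation follow from (\ref{eq:per}). \eop

\section{Applications and examples}

\subsection{Derivatives}

{\bf Proof of Corollary \ref{cor:der}.} Fix $t_0\ge0$ and let $v:=u(t_0,0)$. The field $u(t_0+t,x+tv)-v$ solves (\ref{eq:B}) with the force $g(t_0+t,x+tv)$, whose space derivatives obey the same bounds as those of $g$. By (\ref{eq:mp}), this field is bounded on $[0,1]\times\T^2$ by $\osc u_{t_0}+\sup|g|$.

We use the interior gradient estimate for linear parabolic equations \cite{LSU}. It states that if $f$, $b$ and $(\partial_t-\nu\Delta+b\cdot\nabla)f$ are bounded on $[s,1]\times\T^2$, then $\nabla f$ is bounded on $[s',1]\times\T^2$ for $s'>s$, by a constant depending only on these bounds, on $\nu$ and on $s'-s$. Apply it successively to the above field and to its space derivatives. This bounds $\|\nabla^ju_{t_0+1}\|_\infty$ by a non-decreasing function of $\osc u_{t_0}$, which depends only on $j$, $\nu$ and $g$. Theorem \ref{th:main} (ii) concludes the proof. \eop

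\subsection{Stationary states}\label{sec:kicks}

We first justify (\ref{eq:chain}). Galilean invariance reads $\Phi(f+v)=(\Phi f)(\cdot-v)+v$. Let $v_n$ be the spatial mean of $u_n$, let $a_0:=0$ and $a_{n+1}:=a_n+v_n$. Then $f_n:=u_n(\cdot+a_n)-v_n$ satisfies (\ref{eq:chain}) with the kicks $\xi_{n+1}(\cdot+a_{n+1})$. The shift $a_{n+1}$ depends only on the earlier kicks, so the shifted kicks are again independent, with the same law.

The map $\Phi$ is continuous for the uniform norm. By the parabolic estimate just quoted, it sends bounded sets to sets which are bounded in every $C^j$. A field $f$ of mean zero satisfies $\|f\|_\infty\le\Per(f)/2$. Theorem \ref{th:main} (i) and Lemma \ref{lem:char} (iii), with $g=0$, give for every $K\ge1$
\begin{equation}\label{eq:drift}
\Per(f_{n+1})\le\Per(f_n)-K\,{\bf 1}_{\{\Per(f_n)\ge R(\nu,K)\}}+\Per(\xi_{n+1}).
\end{equation}

\medskip

{\bf Proof of Theorem \ref{th:kicks}.} (i) Start from $f_0=0$. Taking expectations in (\ref{eq:drift}) and summing over $n$,
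\[
\frac1N\sum_{n<N}\PP\big(\Per(f_n)\ge R(\nu,K)\big)\le\frac{\E\Per(\xi_1)}{K}.
\]
Here $K$ is arbitrary, $\Pi\Phi$ sends $\{\Per\le R\}$ to a relatively compact set, and the law of $\xi_1$ is tight. So the averages $\frac1N\sum_{n<N}{\rm Law}(f_{n+1})$ form a tight sequence. The chain is Feller, and every limit point is a stationary measure by the Krylov--Bogoliubov argument.

\medskip

(ii) We use Harris' theorem in the following form \cite{HMS}. Suppose that a function $\mathcal V\ge1$ satisfies $\E\,\mathcal V(f_1)\le\frac12\mathcal V(f_0)+C$ for all $f_0$. Suppose also that for every $A$ there is $\delta>0$ such that the transition laws from any two points of $\{\mathcal V\le A\}$ are at distance at most $1-\delta$. Then there is a unique stationary measure $\mu$, and $\|{\rm Law}(f_n)-\mu\|_{TV}\le C'\rho^n\mathcal V(f_0)$ with $\rho<1$.

Let $\mathcal V_\lambda:=e^{\lambda\Per}$ with $\lambda>0$. By Fernique's theorem, $c_\lambda:=\E\,e^{\lambda\Per(\xi_1)}<\infty$. By (\ref{eq:drift}),
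\[
\E\,\mathcal V_\lambda(f_1)\le c_\lambda e^{-\lambda K}\,\mathcal V_\lambda(f_0)+c_\lambda e^{\lambda R(\nu,K)} .
\]
The first hypothesis holds once $K$ is so large that $c_\lambda e^{-\lambda K}\le1/2$.

The transition law from $f$ is the law of $\Pi\xi_1$ shifted by $\Pi\Phi f$. For $f\in\{\mathcal V_\lambda\le A\}$ these shifts are bounded in $H^r$. They are therefore bounded in the Cameron--Martin norm, by the closed graph theorem. Two shifts of a Gaussian measure at Cameron--Martin distance $\kappa$ are at the same total variation distance as $\mathcal N(0,1)$ and $\mathcal N(\kappa,1)$. This gives the second hypothesis.

Taking $\lambda=1$ yields uniqueness and mixing. Finally, for every $\lambda$ the expectations $\E\,\mathcal V_\lambda(f_n)$ are bounded in $n$, so $\int\mathcal V_\lambda\,d\mu<\infty$ by Fatou's lemma. \eop

\subsection{Dependence on the viscosity, and localized forces}\label{sec:ex}

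Here is the example announced in Remark 3. Let $b(y):=-\sin4\pi y$. Define $f$ on $[0,1/4]$ by $f(0)=0$ and
\[
f'(y)=\frac1\nu\int_y^{1/4}\sin(2\pi y')\,\exp\Big(\frac1\nu\int_y^{y'}\sin(4\pi\zeta)\,d\zeta\Big)\,dy' .
\]
Extend $f$ to a function which is odd about $0$ and even about $1/4$. It is a smooth $1$-periodic solution of $bf'-\nu f''=\sin2\pi y$. Hence $u:=(f(x_2),b(x_2))$ is a steady solution of (\ref{eq:B}) with the force
\[
g=\big(\sin2\pi x_2,\ (bb'-\nu b'')(x_2)\big).
\]
For $y\le1/16$ and $y'\ge3/16$, the inner integral is at least $\sqrt2/(4\pi)>1/9$. So $\osc u\ge f(1/4)\ge c\,e^{1/(9\nu)}$ for $\nu\le1$. The second component separates two opposite streams by an exponentially high barrier. Theorem \ref{th:main} shows in particular that, for fixed $\nu$, the flow cannot use its own large velocity to raise such barriers without limit.

Nothing of this kind happens for localized forces.

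\begin{Proposition}\label{prop:loc}
Let $d\ge1$, and let $u$ be a bounded classical solution of (\ref{eq:B}) on $[0,T]\times\R^d$. Assume that $|g(t,x)|\le b(|x|)$, with $b$ continuous, non-increasing and integrable on $\R_+$. Then
\[
\|u_t\|^2_\infty\le A^2:=\|u_0\|_\infty^2+4\int_0^\infty b .
\]
\end{Proposition}

{\bf Proof.} The interval $[\|u_0\|_\infty,A]$ is invariant, for decreasing $y$, under the ordinary differential equation
\[
2\nu S'(y)=S(y)^2-\|u_0\|_\infty^2-2\int_{-\infty}^yb(|y'|)\,dy' .
\]
So this equation has a solution on $\R$ with values in that interval. This solution has a bounded derivative and satisfies $SS'-\nu S''=b(|y|)$. For a unit vector $e$, the function $\psi:=e\cdot u-S(e\cdot x)$ is initially non-positive, and
\[
\cL\psi+S'(e\cdot x)\,\psi=e\cdot g-b(|e\cdot x|)\le0 .
\]
By the maximum principle $\psi\le0$, and so $e\cdot u\le A$. \eop

\section{Auxiliary estimates}

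We gather the three elementary lemmas used above.

\begin{Lemma}[change of drift]\label{lem:girsanov}
Let $(b_s)_{s\le1}$ be a bounded, progressively measurable process in $\R^2$. There is a probability $\QQ$ under which $B-\int_0^\cdot b$ is an $(\cF_s)$-Brownian motion with covariance $2\nu s\,{\rm Id}$, and
\begin{equation}
\|\PP-\QQ\|_{TV}\le\Big(\frac1{8\nu}\,\E\int_0^1|b_s|^2ds\Big)^{1/2}.
\end{equation}
In particular, the laws of $B$ and of $B-\int_0^\cdot b$ under $\PP$ are at most this far apart.
\end{Lemma}

{\bf Proof.} By Girsanov's theorem we may take
\[
\frac{d\QQ}{d\PP}=\exp\Big(\frac1{2\nu}\int_0^1b\cdot dB-\frac1{4\nu}\int_0^1|b|^2\Big).
\]
The entropy of $\PP$ relative to $\QQ$ equals $\frac1{4\nu}\E\int_0^1|b|^2$. Pinsker's inequality gives the bound. \eop

\medskip

The second lemma is a finite form of Kronecker's theorem, which we prove by Weyl's method.

\begin{Lemma}[resonances]\label{lem:kron}
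For every $\delta>0$ there is $H\ge1$ with the following property. If $y,w\in\R^2$ and the segment $\{y+sw:1\le s\le2\}$ stays at distance at least $\delta$ from $\Z^2$, then there is a primitive vector $m\in\Z^2$ with $|m|\le H$ and $|m\cdot w|\le H$.
\end{Lemma}

{\bf Proof.} Fix a smooth periodic function $\chi$ of mean $1$ which vanishes at all points at distance at least $\delta$ from $\Z^2$. Suppose that $|m\cdot w|>H$ for all $m\in\Z^2$ with $0<|m|\le H$. Expanding $\chi$ in Fourier series,
\[
0=\int_1^2\chi(y+sw)\,ds\ge1-\sum_{|m|>H}|\hat\chi(m)|-\frac1{\pi H}\sum_m|\hat\chi(m)| .
\]
This is false for $H$ large, depending only on $\chi$. So some non-zero $m$ satisfies both bounds. Dividing $m$ by the greatest common divisor of its entries preserves them. \eop

\begin{Lemma}[overlap of long caps]\label{lem:caps}
With the notation (\ref{eq:cap}), for every $z\in\cC$ and $\lambda>0$,
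\begin{equation}
\big|\{e\in S^1:\ z\in\Kap(e),\ \ell(e)>\lambda\}\big|\le16\pi U/\lambda .
\end{equation}
\end{Lemma}

{\bf Proof.} We may assume that $\lambda>4U$. Let $\theta_0:=\arcsin(4U/\lambda)\le2\pi U/\lambda$. For $e$ in the above set, there are $z'\in\Kap(e)$ and a sign $\pm$, which we call the type of $e$, such that
\[
\pm e^\perp\cdot(z'-z)>\lambda/2,\qquad |e\cdot(z'-z)|\le U .
\]
Let $e':=\cos\theta\,e\pm\sin\theta\,e^\perp$ with $\theta_0\le\theta\le\pi/2$. Then
\[
\phi_{e'}(z)\ge e'\cdot(z'-z)>\tfrac\lambda2\sin\theta_0-U=U,
\]
so $z\notin\Kap(e')$. Thus two directions of the set which have the same type and lie in the same quarter of the circle differ by an angle less than $\theta_0$. There are two types and four quarters, so the set has measure at most $8\theta_0$. \eop

\begin{thebibliography}{99}
\small

\bibitem{BL} I. B\'ar\'any, D. G. Larman. {\em Convex bodies, economic cap coverings, random polytopes}, Mathematika {\bf 35}, 274--291 (1988).

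\bibitem{BFK} J. Bec, U. Frisch, K. Khanin. {\em Kicked Burgers turbulence}, J. Fluid Mech. {\bf 416}, 239--267 (2000).

\bibitem{BK} J. Bec, K. Khanin. {\em Burgers turbulence}, Phys. Rep. {\bf 447}, 1--66 (2007).

\bibitem{Bor} A. Boritchev. {\em Multidimensional potential Burgers turbulence}, Comm. Math. Phys. {\bf 342}, 441--489 (2016).

\bibitem{BDZZ} Z. Brze\'zniak, Z. Dong, S. Zhang, G. Zhou. {\em Global well-posedness and backward uniqueness of stochastic 3D Burgers equation with randomized $L^2$ initial data}, arXiv:2611.41130.

\bibitem{BGN} Z. Brze\'zniak, B. Goldys, M. Neklyudov. {\em Multidimensional stochastic Burgers equation}, SIAM J. Math. Anal. {\bf 46}, 871--889 (2014).

\bibitem{CI} P. Constantin, G. Iyer. {\em A stochastic Lagrangian representation of the three-dimensional incompressible Navier--Stokes equations}, Comm. Pure Appl. Math. {\bf 61}, 330--345 (2008).

\bibitem{DGWZ} Z. Dong, B. Guo, J.-L. Wu, G. Zhou. {\em Global well-posedness and regularity of stochastic 3D Burgers equation with multiplicative noise}, SIAM J. Math. Anal. {\bf 55} (2023).

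\bibitem{EKMS} W. E, K. Khanin, A. Mazel, Ya. Sinai. {\em Invariant measures for Burgers equation with stochastic forcing}, Ann. of Math. {\bf 151}, 877--960 (2000).

\bibitem{GIKP} D. Gomes, R. Iturriaga, K. Khanin, P. Padilla. {\em Viscosity limit of stationary distributions for the random forced Burgers equation}, Mosc. Math. J. {\bf 5}, 613--631 (2005).

\bibitem{HMS} M. Hairer, J. C. Mattingly, M. Scheutzow. {\em Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations}, Probab. Theory Related Fields {\bf 149}, 223--259 (2011).

\bibitem{IK} R. Iturriaga, K. Khanin. {\em Burgers turbulence and random Lagrangian systems}, Comm. Math. Phys. {\bf 232}, 377--428 (2003).

\bibitem{KL} A. A. Kiselev, O. A. Ladyzhenskaya. {\em On the existence and uniqueness of the solution of the nonstationary problem for a viscous, incompressible fluid}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 21}, 655--680 (1957).

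\bibitem{KS} S. Kuksin, A. Shirikyan. {\em Mathematics of two-dimensional turbulence}, Cambridge University Press (2012).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'ceva. {\em Linear and quasilinear equations of parabolic type}, American Mathematical Society (1968).

\bibitem{OS} A. Ohashi, E. Shamarova. {\em Classical solution to a multidimensional stochastic Burgers equation via forward-backward SDEs}, arXiv:1602.06268.

\bibitem{PR} B. C. Pooley, J. C. Robinson. {\em Well-posedness for the diffusive 3D Burgers equations with initial data in $H^{1/2}$}, in: Recent progress in the theory of the Euler and Navier--Stokes equations, Cambridge University Press (2016).

\bibitem{Sin} Ya. G. Sinai. {\em Two results concerning asymptotic behavior of solutions of the Burgers equation with force}, J. Stat. Phys. {\bf 64}, 1--12 (1991).

\bibitem{U1} J. Unterberger. {\em Global existence for strong solutions of viscous Burgers equation. (1) The bounded case}, arXiv preprint (March 2015).

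\bibitem{U2} J. Unterberger. {\em Global existence and smoothness for solutions of viscous Burgers equation. (2) The unbounded case: a characteristic flow study}, arXiv:1510.01539.

\bibitem{Wei} H. F. Weinberger. {\em Invariant sets for weakly coupled parabolic and elliptic systems}, Rend. Mat. {\bf 8}, 295--310 (1975).

\end{thebibliography}

\end{document}
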